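\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label={\rm(\roman*)},itemsep=2pt}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{qn}[thm]{Question}

\newcommand{\scol}{\mathrm{scol}}
\newcommand{\bn}{\mathrm{bn}}
\newcommand{\tn}{\mathrm{tn}}
\newcommand{\link}{\mathrm{link}}
\newcommand{\WL}{\mathrm{well}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Shallow brambles and strong coloring numbers\\ have the same polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the strong $r$-coloring number of any graph is at most a constant times a weighted geometric mean of its bramble numbers at depths $2r,4r,8r,\ldots$. Hence a graph class has strong $r$-coloring numbers $O(r^a)$ if and only if it has depth-$r$ bramble numbers $O(r^a)$. It follows that classes with polynomial expansion have polynomial strong coloring numbers, which answers a question of Joret and Wood. More precisely, expansion $O(r^a)$ gives strong coloring numbers $O(r^{2a+1})$, and this exponent is optimal. We also determine exactly which extra factors suffice when a single vertex order has to serve all radii.
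\end{abstract}

\section{Introduction}

The sparsity of a graph $G$ at scale $r$ can be measured through its minors or through orders of its vertices. A \emph{depth-$r$ minor} of $G$ is a minor with a model whose branch sets all induce subgraphs of radius at most $r$. We write $\nabla_r(G)$ for the largest ratio $|E(H)|/|V(H)|$ over such minors $H$, and $\omega_r(G)$ for the largest number of vertices of a complete one. Following Ne\v{s}et\v{r}il and Ossona de Mendez~\cite{NO}, a class has \emph{bounded expansion} if $\nabla_r$ is bounded on it by a function of $r$, and \emph{polynomial expansion} if it is bounded by a polynomial in $r$. For classes closed under subgraphs, polynomial expansion is equivalent to having strongly sublinear separators~\cite{DN}.

Now let $\pi$ be a linear order on $V(G)$. A vertex $u$ is \emph{strongly $r$-reachable} from $v$ if $u=v$, or if $u$ precedes $v$ and some $v$--$u$ path of length at most $r$ has all its internal vertices after $v$. Let $\scol_r(G,\pi)$ be the largest number of vertices strongly $r$-reachable from one vertex. The \emph{strong $r$-coloring number} of Kierstead and Yang~\cite{KY} is
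\[
\scol_r(G):=\min_\pi \scol_r(G,\pi).
\]
By a theorem of Zhu~\cite{Zhu}, a class has bounded expansion exactly when each $\scol_r$ is bounded on it. Polynomial strong coloring numbers imply polynomial expansion~\cite{ER}, and Joret and Wood asked about the converse.

\begin{qn}[see~\cite{ER}]\label{q:JW}
Is $\scol_r$ bounded by a polynomial in $r$ on every class with polynomial expansion?
\end{qn}

With this question in mind, Bousquet, Cames van Batenburg, Esperet, Joret and Micek~\cite{BCEJM} defined depth-$r$ versions of the bramble number, tangle number, linkedness and well-linkedness. Their main theorem ties these four parameters polynomially to each other and to $\omega_r$, up to a constant factor in the depth. For strong coloring numbers it gives only one direction: a shallow bramble of large order forces $\scol$ to be large. They also observed, using graphs of large girth, that $\scol_r$ cannot be bounded in terms of the bramble number at any single depth depending only on $r$.

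We prove the missing direction by using all depths together (Theorem~\ref{thm:main}). On the polynomial scale our bound loses only a constant factor, so it is a bounded-radius counterpart of the duality between treewidth and brambles due to Seymour and Thomas~\cite{ST}. It answers Question~\ref{q:JW} positively, with the optimal exponent. The other two questions of~\cite{BCEJM} ask for weaker bounds, so they have positive answers as well.

\subsection*{Related work}

The general upper bounds on $\scol_r$ in terms of $\nabla_r$ that we are aware of have an exponent growing at least linearly with $r$; see~\cite{GKRSS} and the survey~\cite{Sie}. Polynomial bounds were known for particular classes, such as proper minor-closed classes~\cite{HOQRS} and various intersection graphs (see~\cite{DPUY}). Micek and Ueckerdt~\cite{MU} recently showed that $d$-dimensional grids have strong $r$-coloring numbers $\Theta_d(r^{d-1})$, with a shallow bramble as the lower bound. Our results show that shallow brambles always certify the correct exponent. For weak coloring numbers, the analogue of Question~\ref{q:JW} has a negative answer~\cite{GKRSS,DPUY}.

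Van den Heuvel and Kierstead~\cite{HK} proved that every graph has one order $\pi$ such that $\scol_r(G,\pi)\le(2^r+1)\,\scol_{2r}(G)^{4r}$ for all $r$, and they showed that two radii can require different optimal orders. For classes with polynomial expansion we reduce the cost of using one order to slightly more than a factor $\log r$, and we show that this cost is necessary.

\subsection*{Organization of the paper}

Section~\ref{sec:def} fixes the terminology. Section~\ref{sec:res} recalls the theorem of~\cite{BCEJM} and states our results, which are proved in Section~\ref{sec:proof}. Section~\ref{sec:ccl} contains further consequences and an open question.

\section{Definitions and notation}\label{sec:def}

Graphs are finite, simple and non-empty, and logarithms are binary. An \emph{$r$-ball} of a graph consists of the vertices within distance $r$ of some vertex. A parameter $p_r$ \emph{is $O(r^a)$ on a class $\mathcal C$} if for some constant $c$ we have $p_r(G)\le cr^a$ for all $G\in\mathcal C$ and all integers $r\ge1$.

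The following parameters are from~\cite{BCEJM}. All of them are non-decreasing in $r$.
\begin{itemize}
\item A \emph{depth-$r$ bramble} is a family of vertex sets, each inducing a connected subgraph of radius at most $r$, any two of which intersect or are joined by an edge. Its \emph{order} is the least size of a set meeting all its members. The largest order of a depth-$r$ bramble is $\bn_r(G)$.
\item Such a bramble is a \emph{depth-$r$ tangle} if any three members share a vertex or all meet a common edge. The largest order of a depth-$r$ tangle is $\tn_r(G)$.
\item A set $S$ is \emph{depth-$r$ $k$-linked} if, whenever $|X|<k$, some $r$-ball of $G-X$ contains more than half of $S$. The largest $k$ for which such a set exists is $\link_r(G)$.
\item A set $S$ is \emph{depth-$r$ well-linked} if, whenever $A,B\subseteq S$ and $|X|<|A|=|B|$, the graph $G-X$ has an $A$--$B$ path of length at most $r$. The largest size of such a set is $\WL_r(G)$.
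\end{itemize}
We have $1\le\link_r(G)\le|V(G)|$. By definition, for every $S\subseteq V(G)$ there is a set $X$ with $|X|\le\link_r(G)$ such that every $r$-ball of $G-X$ contains at most half of $S$. We call $X$ an \emph{$r$-separator} for $S$.

For $Y\subseteq V(G)$ and $v\notin Y$, the \emph{$r$-projection} $P_r(v,Y)$ is the set of vertices of $Y$ joined to $v$ by a path of length at most $r$ with no internal vertex in $Y$. If $Y$ is the set of predecessors of $v$ in an order, then the vertices strongly $r$-reachable from $v$ are those of $\{v\}\cup P_r(v,Y)$. Note also that
\begin{equation}\label{eq:union}
P_r(v,Y\cup Z)\subseteq P_r(v,Y)\cup P_r(v,Z)\qquad\text{for all }v\notin Y\cup Z.
\end{equation}

\section{Main results}\label{sec:res}

The main theorem of Bousquet et al.\ gives the following inequalities.

\begin{thm}[{\cite[Theorem 4]{BCEJM}}]\label{thm:known}
For every graph $G$ and integer $r\ge0$,
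\begin{enumerate}
\item $\omega_r(G)\le\bn_r(G)\le\scol_{4r+1}(G)$;
\item $\bn_r(G)\le(5r+1)\,\omega_{5r+1}(G)^2$;
\item $\link_r(G)\le\bn_r(G)\le2\,\link_{3r+1}(G)$;
\item $\tn_r(G)\le\bn_r(G)\le3\,\tn_{3r+1}(G)$;
\item $\bn_r(G)\le\WL_{4r+1}(G)$ and $\WL_r(G)\le4(1+\link_{3r}(G))^2$.
\end{enumerate}
\end{thm}

Our main result is a converse to the second inequality in (i). The exponents in the products below sum to $1$.

\begin{thm}\label{thm:main}
For every graph $G$ and integer $r\ge1$,
\[
\scol_r(G)\le801\prod_{j\ge1}\link_{2^jr}(G)^{2^{-j}}\le801\prod_{j\ge1}\bn_{2^jr}(G)^{2^{-j}}.
\]
\end{thm}

We also replace the quadratic bound in (v) by an almost linear one.

\begin{thm}\label{thm:well}
For every graph $G$ and integers $r\ge0$ and $t\ge1$,
\[
\WL_r(G)\le4\,\link_{(t+1)r}(G)^{1+1/t}.
\]
\end{thm}

For graph classes we obtain the following statement. Its second item answers Question~\ref{q:JW}.

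\begin{thm}\label{thm:classes}
Let $\mathcal C$ be a graph class and let $a\ge0$.
\begin{enumerate}
\item If one of $\scol_r,\bn_r,\link_r,\tn_r,\WL_r$ is $O(r^a)$ on $\mathcal C$, then the first four are $O(r^a)$ on $\mathcal C$, and $\WL_r$ is $O(r^{a+\eps})$ on $\mathcal C$ for every $\eps>0$.
\item If $\nabla_r$ or $\omega_r$ is $O(r^a)$ on $\mathcal C$, then $\scol_r$ is $O(r^{2a+1})$ on $\mathcal C$.
\end{enumerate}
Moreover, for every $a>0$ there is a class on which $\nabla_r$ is $O(r^a)$ and $\scol_r$ is not $O(r^b)$ for any $b<2a+1$.
\end{thm}

If we measure density in place of bramble order, a single depth is enough. The next theorem gives a second answer to Question~\ref{q:JW}, which does not rely on Theorem~\ref{thm:known}.

\begin{thm}\label{thm:density}
Let $r,d\ge1$ be integers. Every graph $G$ with $\nabla_{r-1}(G)\le d$ satisfies
\[
\scol_r(G)\le20\,rd^2\log(8rd).
\]
\end{thm}

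The orders in these theorems depend on $r$. Our last result determines the cost of removing this dependence.

\begin{thm}\label{thm:uniform}
Let $a>0$, let $h\colon\{1,2,\ldots\}\to[1,\infty)$ be non-decreasing, and let $\sigma:=\sum_{i\ge0}1/h(2^i)$.
\begin{enumerate}
\item If $\sigma<\infty$, there is a constant $C=C(a,h)$ such that every graph $G$ with $\bn_r(G)\le cr^a$ for all $r\ge1$ has an order $\pi$ with
\[
\scol_r(G,\pi)\le Cc\,r^ah(r)\qquad\text{for all }r\ge1.
\]
\item If $\sigma=\infty$, there is a class on which $\scol_r$ and $\bn_r$ are $O(r^a)$, and which contains, for every $C$, a graph $G$ such that every order $\pi$ satisfies $\scol_r(G,\pi)>Cr^ah(r)$ for some $r\ge1$.
\end{enumerate}
\end{thm}

For instance, an extra factor of order $\log r\,(\log\log r)^2$ suffices, while $\log r\log\log r$ does not.

\section{The proofs}\label{sec:proof}

We need an order whose initial segments all have small projections. We will first build lists in which most initial segments have this property. Our first lemma, which does not involve graphs, then removes the exceptions.

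Let $V$ be a finite set and let $\F$ be a family of subsets of $V$ with $\emptyset\in\F$. A \emph{procedure} maintains a list of distinct elements of $V$, initially empty. It receives \emph{requests} one at a time, each an element that is not yet listed. It responds by appending the requested element, followed by zero or more further elements. An entry of the list is \emph{bad} if the set of entries before it is not in $\F$. We speak of a \emph{$(C,\eps)$-procedure for $\F$} if, for every $q$ and after the responses to any $q$ requests,
\begin{itemize}
\item the set of listed elements is in $\F$, and
\item the list has at most $Cq$ entries, of which at most $\eps q$ are bad.
\end{itemize}

\begin{lem}\label{lem:chain}
Suppose that $\F$ has a $(C,\eps)$-procedure, where $C\ge1$, $\eps>0$ and $C\eps\le1/4$. Then $V$ has a linear order in which the set of predecessors of each element is a union of two members of $\F$.
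\end{lem}

\begin{proof}
We run copies of the procedure, indexed by $0,1,2,\ldots$, which send requests to each other. At any moment, let $Y_i$ be the set of elements listed by copy $i$, let $B_i$ be the set of its bad entries, and let $q_i$ be the number of requests it has received. The sets $Y_i$ and $B_i$ only grow. Put $B_{-1}:=V$. As long as there are an index $i\ge0$ and an element
\[
v\in(B_{i-1}\cup Y_{i+1})\setminus Y_i,
\]
we choose such a pair, request $v$ from copy $i$, and let it respond.

We claim that $q_i\le(2\eps)^i|V|$ holds at all times for all $i$. The requests to one copy are distinct, so this is clear for $i=0$. Suppose that the claim has held so far and that copy $i\ge1$ receives a request. All its requests lie in the current set $B_{i-1}\cup Y_{i+1}$, and the other copies have not changed. Hence
\[
q_i\le\eps q_{i-1}+Cq_{i+1}\le\left(\tfrac12+2C\eps\right)(2\eps)^i|V|\le(2\eps)^i|V|,
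\]
which proves the claim.

Since $2\eps\le1/2$, the process stops after at most $2|V|$ requests. At that point $V=Y_0\supseteq Y_1\supseteq\cdots$, only finitely many $Y_i$ are non-empty, and $B_i\subseteq Y_{i+1}$ for all $i$. Order $V$ so that, for each $i$, the set $Y_{i+1}$ precedes $Y_i\setminus Y_{i+1}$, and $Y_i\setminus Y_{i+1}$ is ordered as in the list of copy $i$.

Let $v\in Y_i\setminus Y_{i+1}$, and let $Q$ be the set of entries before $v$ in the list of copy $i$. The set of predecessors of $v$ is $Y_{i+1}\cup Q$. We have $Y_{i+1}\in\F$, and $Q\in\F$ because $v\notin B_i$.
\end{proof}

The next lemma is the common source of Theorems~\ref{thm:main} and~\ref{thm:uniform}(i). As in the classical bound on treewidth in terms of linkedness (see~\cite{Reed}), we split a large projection by a balanced separator. At bounded radius, adding the separator can enlarge other projections, and we control this with a potential that counts close pairs at every scale. The stable sets in the proof are analogous to Hrushovski's self-sufficient sets~\cite{Hru}.

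\begin{lem}\label{lem:potential}
Let $G$ be a graph and $r\ge1$ an integer. Put $r_i:=2^ir$ and $k_i:=\link_{r_i}(G)$. If real numbers $0<K_0\le K_1\le\cdots$ satisfy
\begin{equation}\label{eq:cond}
\sum_{i\ge0}\frac{k_{i+1}K_{i+1}}{K_i^2}\le\frac1{100},
\end{equation}
then $G$ has an order $\pi$ such that $\scol_{r_i}(G,\pi)\le2K_i+1$ for all $i\ge0$.
\end{lem}

\begin{proof}
For $Y\subseteq V(G)$ let
\[
\lambda(Y):=\max\bigl\{|P_{r_i}(v,Y)|/K_i:\ i\ge0,\ v\notin Y\bigr\},
\]
with $\lambda(V(G)):=0$. The maximum exists because projections do not change once $r_i\ge|V(G)|$ and the $K_i$ are non-decreasing. Let $\F:=\{Y:\lambda(Y)\le1\}$. By Lemma~\ref{lem:chain} and~\eqref{eq:union}, it suffices to find a $(\frac65,\frac15)$-procedure for $\F$.

\smallskip
\emph{The potential.} For $j\ge1$, let $E_j(Y)$ be the set of unordered pairs of distinct vertices of $Y$ joined by a path of length at most $r_j$ with no internal vertex in $Y$. Define
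\[
\alpha_j:=\frac{20k_j}{K_{j-1}^2}\qquad\text{and}\qquad\Psi(Y):=|Y|+\sum_{j\ge1}\alpha_j|E_j(Y)|.
\]
By~\eqref{eq:cond} we have $\sum_{j\ge1}\alpha_jK_j\le1/5$. In particular, $\Psi$ is finite.

Let $Y,Z\subseteq V(G)$ and consider a pair in $E_j(Y\cup Z)$. If both its vertices are in $Y$, it belongs to $E_j(Y)$. If neither is in $Y$, it belongs to $E_j(Z)$. Otherwise it consists of some $z\in Z\setminus Y$ and a vertex of $P_{r_j}(z,Y)$, and there are at most $|Z|\lambda(Y)K_j$ such pairs. Summing over $j$, we get
\begin{equation}\label{eq:psi}
\Psi(Y\cup Z)\le\Psi(Y)+\Psi(Z)+\tfrac15|Z|\lambda(Y)-\sum_{j\ge1}\alpha_j\,|E_j(Y)\setminus E_j(Y\cup Z)|.
\end{equation}

Call a set \emph{stable} if none of its supersets has a smaller value of $\Psi$. The empty set is stable, with $\Psi(\emptyset)=0$. For each $A\subseteq V(G)$, fix a set $\overline A$ minimizing $\Psi$ among the sets containing $A$. Then $\overline A$ is stable. Since $\Psi(\{v\})=1$, inequality~\eqref{eq:psi} gives
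\begin{equation}\label{eq:step}
\Psi\bigl(\overline{Y\cup\{v\}}\bigr)\le\Psi(Y\cup\{v\})\le\Psi(Y)+\tfrac65\qquad\text{for all }Y\in\F,\ v\in V(G).
\end{equation}

\smallskip
\emph{Every stable set is in $\F$.} Suppose not, and let $Y$ be a stable set of minimum size with $\lambda:=\lambda(Y)>1$. Choose $i$ and $v\notin Y$ so that $S:=P_{r_i}(v,Y)$ has size $m=\lambda K_i$. Put $k:=k_{i+1}$. From~\eqref{eq:cond} and $K_{i+1}\ge K_i$ we get $k\le K_i/100\le m/100$. Let $X=\{x_1,\ldots,x_p\}$ be an $r_{i+1}$-separator for $S$, so that $p\le k$.

We first extend $X$ to a set of small potential. Let $Z_0:=\emptyset$ and $Z_t:=\overline{Z_{t-1}\cup\{x_t\}}$ for $1\le t\le p$. By induction, $\Psi(Z_t)\le6t/5$ and $Z_t\in\F$. Indeed, the first assertion follows from~\eqref{eq:step} applied to $Z_{t-1}$. It implies $|Z_t|\le6k/5<m\le|Y|$, so the stable set $Z_t$ is in $\F$ by the choice of $Y$. Thus $Z:=Z_p$ contains $X$ and satisfies $|Z|\le\Psi(Z)\le6k/5$.

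Any two vertices of $S$ are joined through $v$ by a walk of length at most $2r_i=r_{i+1}$ whose interior avoids $Y$. So they form a pair in $E_{i+1}(Y)$. On the other hand, for each $y\in S\setminus X$, at least $m/2-k$ vertices $y'\in S\setminus X$ are at distance more than $r_{i+1}$ from $y$ in $G-X$. Since $X\subseteq Z$, such a pair $\{y,y'\}$ is not in $E_{i+1}(Y\cup Z)$. Therefore
\[
|E_{i+1}(Y)\setminus E_{i+1}(Y\cup Z)|\ge\tfrac12(m-k)\left(\tfrac m2-k\right)\ge\tfrac15m^2.
\]
As $\alpha_{i+1}m^2/5=4k\lambda^2$, inequality~\eqref{eq:psi} yields
\[
\Psi(Y\cup Z)-\Psi(Y)\le\tfrac65k\left(1+\tfrac\lambda5\right)-4k\lambda^2<0.
\]
This contradicts the stability of $Y$.

\smallskip
\emph{The procedure.} If the listed set is $Y$ and $v$ is requested, append $v$ and then the remaining vertices of $\overline{Y\cup\{v\}}$. After each response the listed set is stable, and hence in $\F$. In particular, no requested entry is bad. By~\eqref{eq:step}, after $q$ requests the listed set $Y$ satisfies $|Y|\le\Psi(Y)\le6q/5$. So at most $q/5$ entries are bad.
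\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
With the notation of Lemma~\ref{lem:potential}, let $L_i:=\prod_{j\ge1}k_{i+j}^{2^{-j}}$. These products converge since $1\le k_j\le|V(G)|$. They are non-decreasing in $i$ and satisfy $L_i^2=k_{i+1}L_{i+1}$. For $K_i:=400\cdot2^iL_i$ we thus have
\[
\sum_{i\ge0}\frac{k_{i+1}K_{i+1}}{K_i^2}=\sum_{i\ge0}\frac{2^{1-i}}{400}=\frac1{100}.
\]
Lemma~\ref{lem:potential} gives $\scol_r(G)\le800L_0+1\le801L_0$. The second inequality follows from Theorem~\ref{thm:known}(iii).
\end{proof}

For well-linkedness we use the standard device of discarding a maximal set that expands poorly.

\begin{proof}[Proof of Theorem~\ref{thm:well}]
Let $k:=\link_{(t+1)r}(G)$ and $\theta:=k^{1/t}\ge1$. Suppose that $S$ is depth-$r$ well-linked and $|S|>4\theta k$. Let $X$ be a $(t+1)r$-separator for $S$. Define a graph $H$ on $S\setminus X$ by joining vertices at distance at most $r$ in $G-X$, and write $N[A]$ for the closed neighborhood of $A$ in $H$. If $A\subseteq V(H)$ and $|A|>k$, then well-linkedness implies that at most $k$ vertices of $H$ lie outside $N[A]$. Hence
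\begin{equation}\label{eq:expand}
|N[A]|\ge|S|-2k>|S|/2>2\theta k\qquad\text{whenever }|A|>k.
\end{equation}

Let $U\subseteq V(H)$ be maximal subject to $|U|\le k$ and $|N[U]|\le\theta|U|$; it may be empty. Let $A\subseteq V(H)\setminus U$ with $1\le|A|\le k$. Then $|N[A\cup U]|>\theta|A\cup U|$, by maximality if $|A\cup U|\le k$ and by~\eqref{eq:expand} otherwise. It follows that $|N[A]\setminus U|>\theta|A|$.

The graph $H-U$ has a vertex because $|S|>4k$. Let $B$ be a $t$-ball of $H-U$. If $|B|\le k$, then applying the last inequality to the $t$ smaller concentric balls gives $|B|>\theta^t=k$, which is absurd. So $|B|>k$, and $N[B]$ contains more than half of $S$ by~\eqref{eq:expand}. But $N[B]$ lies in a $(t+1)r$-ball of $G-X$, contrary to the choice of $X$.
\end{proof}

The lower bound in Theorem~\ref{thm:classes} comes from grids connected along a de Bruijn graph. We estimate the linkedness by counting the congestion of a system of paths, as is done for grids in~\cite{MU}.

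\begin{lem}\label{lem:example}
For all integers $m\ge1$ and $\ell\ge2$ there is a graph $G$ such that
\begin{enumerate}
\item $\nabla_r(G)\le5\cdot2^{m/2}$ for all $r$;
\item $\nabla_r(G)\le6$ whenever $4r+1<\ell$;
\item $\link_{3\ell(m+1)}(G)\ge2^m\ell/(8(m+1))$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $H$ be the graph on $\{0,1\}^m$ in which two distinct words are adjacent if one arises from the other by deleting the first letter and appending a letter. It is connected and has maximum degree at most $4$. For each word $x$ take an $\ell\times\ell$ grid $\Gamma_x$, and assign distinct sides of $\Gamma_x$ to the edges of $H$ at $x$. Number the vertices of a vertical side by their rows and those of a horizontal side by their columns. For each edge of $H$ and each $p\in\{1,\ldots,\ell\}$, join the $p$th vertices of the two assigned sides by a new path of length $\ell$, called a \emph{$p$-strand}. This defines $G$. Let $\Gamma_x^+$ be the subgraph induced by $\Gamma_x$ and the interiors of the strands attached to it. Each $\Gamma_x^+$ is planar, and each vertex lies in one or two of these subgraphs.

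(i) Draw each grid in a disc, and draw the $\ell$ strands of each edge of $H$ in a band, twisted if necessary. Capping the boundary components embeds $G$ in a closed surface of Euler characteristic at least $|V(H)|-|E(H)|\ge-2^m$. By Euler's formula, an $N$-vertex minor of $G$ has at most $3N+3\cdot2^m$ edges. Its density is therefore at most $\min\{N/2,\ 3+3\cdot2^m/N\}\le5\cdot2^{m/2}$.

(ii) Consider a depth-$r$ model of an $N$-vertex minor. Two adjacent branch sets together induce a connected graph of diameter at most $4r+1<\ell$. This graph meets at most one grid, so it lies in some $\Gamma_x^+$. The branch sets contained in a given $\Gamma_x^+$ induce a planar subgraph of the minor. These planar subgraphs cover all edges of the minor and use each vertex at most twice, so the minor has at most $6N$ edges.

(iii) Write $(x,p)$ for the vertex of $\Gamma_x$ in row $p$ and column $p$, and let $S$ be the set of these vertices. Let $D_p$ be the union of all $p$th rows, $p$th columns and $p$-strands. Each vertex lies in at most two of the $D_p$.

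We define a route from $(x,p)$ to $(y,q)$. Sliding a window of length $m$ along the concatenation of $x$ and $y$ gives words $x=w_0,w_1,\ldots,w_m=y$, where consecutive words are equal or adjacent. Whenever $w_{i-1}\ne w_i$, go from $(w_{i-1},p)$ to $(w_i,p)$ within $D_p$, along the $p$-strand between their grids. This takes at most $3\ell$ steps. Finally go from $(y,p)$ to $(y,q)$ along row $p$ and column $q$. The route has length at most $3\ell(m+1)$.

Choose $x,y,p,q$ independently and uniformly, so that each $w_i$ is uniform. A vertex $z$ of $\Gamma_w^+$ can lie on the route only if $w\in\{w_0,\ldots,w_m\}$ and $z\in D_p\cup D_q$. This has probability at most $(m+1)2^{-m}\cdot4/\ell$. Thus a set $X$ with $|X|<2^m\ell/(8(m+1))$ meets fewer than half of the routes. For some starting vertex, more than half of its routes avoid $X$, so its $3\ell(m+1)$-ball in $G-X$ contains more than half of $S$.
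\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classes}]
If one of the five parameters is $O(r^a)$ on $\mathcal C$, then Theorem~\ref{thm:known} gives a constant $c$ with $\link_r(G)\le cr^a$ for all $G\in\mathcal C$ and $r\ge1$. Since $\sum_{j\ge1}j2^{-j}=2$, Theorem~\ref{thm:main} yields
\[
\scol_r(G)\le801\cdot4^a\,c\,r^a.
\]
The rest of (i) follows from Theorem~\ref{thm:known}, and from Theorem~\ref{thm:well} with $t\ge a/\eps$. For (ii), note that $\omega_r\le2\nabla_r+1$. So in both cases $\bn_r$ is $O(r^{2a+1})$ by Theorem~\ref{thm:known}(ii), and (i) applies.

For the last assertion, let $G_m$ be the graph of Lemma~\ref{lem:example} with $\ell:=\lceil2^{m/(2a)}\rceil$, and let $r\ge1$. If $4r+1<\ell$, then $\nabla_r(G_m)\le6$. Otherwise $\nabla_r(G_m)\le5\ell^a\le5(5r)^a$. So $\nabla_r$ is $O(r^a)$ on $\{G_m:m\ge1\}$. For $R:=12\ell(m+1)+1$, Theorem~\ref{thm:known} gives
\[
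\scol_R(G_m)\ge\frac{2^m\ell}{8(m+1)}=R^{2a+1-o(1)}\qquad\text{as }m\to\infty.\qedhere
\]
\end{proof}

To prove Theorem~\ref{thm:density} we apply Lemma~\ref{lem:chain} to a different procedure. Its basic step comes from the closure lemma of Drange et al.~\cite{Drange}. We always perform this step at a most loaded vertex; a similar rule has been studied for dynamic edge orientations~\cite{KS}.

\begin{proof}[Proof of Theorem~\ref{thm:density}]
The list will be divided into consecutive \emph{parts} $T_1,T_2,\ldots$. If $Y$ is the union of the current parts, a vertex $v\notin Y$ \emph{sees} the parts that meet $P_r(v,Y)$. The \emph{load} is the largest number of parts seen by a vertex outside $Y$, or $0$ if $Y=V(G)$.

A requested vertex is appended as a part by itself. Then, while the load is at least $2d$, we repeat the following step. Choose a vertex $v$ attaining the load. For each of the $2d$ most recent parts that $v$ sees, take a path witnessing this and delete its end in $Y$. Append the union of these paths as a new part. Each part induces a subgraph of radius at most $r-1$ and has at most $s:=2dr$ vertices.

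Let $\mu_j$ be the load just before $T_j$ is appended. Then $\mu_j<2d$ exactly when $T_j$ is a requested vertex. Suppose that $\mu:=\mu_j\ge2d$, and let $T_{i_1},\ldots,T_{i_\mu}$, with $i_1<\cdots<i_\mu$, be the parts seen by the vertex $v$ chosen for $T_j$. Just before $T_{i_p}$ was appended, $v$ was unlisted and saw $T_{i_1},\ldots,T_{i_{p-1}}$ along the same paths. Hence $\mu_{i_p}\ge p-1$. It follows that $T_j$ is adjacent to $2d$ earlier parts $T_i$ with $\mu_i\ge\mu_j-2d$.

After $q$ requests, let $N_t$ be the number of parts with $\mu_j\ge2dt$, for each integer $t\ge0$. These parts are the branch sets of a depth-$(r-1)$ minor with at least $2dN_{t+1}$ edges, so $N_{t+1}\le N_t/2$. As $N_0-N_1=q$, we get $N_0\le2q$ and $N_t\le2^{1-t}q$.

Fix $t:=\lceil2\log(4s)\rceil$, and let $\F$ consist of the sets $Y$ with $|P_r(v,Y)|\le2dts$ for all $v\notin Y$. After each response the load is less than $2d$, so the listed set is in $\F$. The entries before a vertex of $T_j$ form the set $T_1\cup\cdots\cup T_{j-1}$ together with a subset of $T_j$. By~\eqref{eq:union}, all $r$-projections on this set have size at most $(\mu_j+1)s$. So $T_j$ has no bad entry unless $\mu_j\ge2dt$. The list therefore has at most $2sq$ entries, and at most $s2^{1-t}q\le q/(8s)$ of them are bad.

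We have found a $(2s,\frac1{8s})$-procedure for $\F$. Lemma~\ref{lem:chain} and~\eqref{eq:union} give
\[
\scol_r(G)\le1+4dts=1+8rd^2\lceil2\log(8rd)\rceil\le20\,rd^2\log(8rd).\qedhere
\]
\end{proof}

It remains to consider orders that serve all radii.

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
(i) Let $x_0:=h(1)$ and $x_{i+1}:=\min\{2x_i,h(2^{i+1})\}$. Then $x_i\le h(2^i)$ and $x_i\le x_{i+1}\le2x_i$. Each $x_i$ equals $2^{i-j}h(2^j)$ for some $j\le i$, so
\[
\sum_{i\ge0}\frac1{x_i}\le\sum_{j\ge0}\sum_{i\ge j}\frac{2^{j-i}}{h(2^j)}=2\sigma.
\]
We apply Lemma~\ref{lem:potential} with $r_i=2^i$ and $K_i:=Dc\,2^{ai}x_i$, where $D:=400\cdot4^a\sigma$. Since $k_i\le\bn_{2^i}(G)\le c2^{ai}$, we have
\[
\sum_{i\ge0}\frac{k_{i+1}K_{i+1}}{K_i^2}\le\sum_{i\ge0}\frac{2\cdot4^a}{Dx_i}\le\frac1{100}.
\]
For $2^i\le r<2^{i+1}$, the resulting order satisfies $\scol_r(G,\pi)\le2K_{i+1}+1\le2^{a+2}Dc\,r^ah(r)+1$. As $c\ge\bn_1(G)\ge1$, this proves (i).

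\smallskip
(ii) We build one graph $G$ for each integer $C\ge1$. For $j\ge1$, let $f_j:=\lceil2^{aj}\rceil$ and let $n_j$ be the least power of two greater than $Cf_jh(2^j)$. Then $n_j$ divides $n_{j+1}$, and $f_j/n_j\ge1/(2Ch(2^j))$. Since $\sigma=\infty$, we can choose $J$ with $\sum_{j=1}^Jf_j/n_j\ge1$.

Let $U:=\{1,\ldots,n_J\}$. For each $j\le J$, partition $U$ into intervals of size $n_j$, called \emph{$j$-blocks}. These partitions are nested. For $j=1,\ldots,J$ in turn, choose in each $j$-block $f_j$ elements that were not chosen before, or all such elements if fewer remain. Call them \emph{$j$-hubs}. At step $j$, all $j$-blocks contain equally many unchosen elements. So either some step exhausts $U$, or every step $j$ chooses exactly $|U|f_j/n_j$ elements. In both cases every element of $U$ becomes a hub. To obtain $G$, join each $j$-hub to every other element of its $j$-block by a new path of length $2^j$.

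Let $\pi$ be any order of $V(G)$, and let $v$ be the last vertex of $U$ in $\pi$. Say that $v$ is a $j$-hub. The $n_j-1$ paths added for $v$ are disjoint apart from $v$, and each ends at a predecessor of $v$. The first predecessor of $v$ met along each path is strongly $2^j$-reachable from $v$. Thus
\[
\scol_{2^j}(G,\pi)\ge n_j>C2^{aj}h(2^j).
\]

Now fix $r\ge1$ and let $m:=\min\{J,\lfloor\log r\rfloor\}$. List the $m$-hubs first, then the $(m-1)$-hubs, and so on down to the $1$-hubs. Continue with the rest of $U$, and end with the vertices outside $U$. A vertex outside $U$ strongly reaches itself and at most one vertex in each direction along its path.

Let $v\in U$, and let $P$ be a path witnessing that some $u\ne v$ is strongly $r$-reachable from $v$. Then $u\in U$, so $P$ is a concatenation of added paths. Let the longest of them have length $2^j$, so that $j\le m$. All vertices of $U$ on $P$ lie in one $j$-block, and one of them is a $j$-hub. As $u$ is the earliest vertex of $P$ in our order, it is an $i$-hub for some $j\le i\le m$, and it lies in the $i$-block of $v$. We conclude that
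\[
\scol_r(G)\le3+\sum_{i=1}^mf_i\le c_ar^a,
\]
where $c_a$ depends only on $a$. The bound on $\bn_r$ follows from Theorem~\ref{thm:known}(i).
\end{proof}

\section{Final remarks}\label{sec:ccl}

The weights in Theorem~\ref{thm:main} cannot decay substantially faster. Suppose that all graphs satisfy $\scol_1(G)\le C\prod_{j\ge1}\bn_{2^j}(G)^{w_j}$, where the $w_j$ are non-negative and sum to $1$. Fix $m\ge1$ and let $g:=2^{m+3}+4$. For every $D\ge3$ there is a $D$-regular graph of girth at least $g$ with at most $4D^g$ vertices~\cite{ES}. It has $\scol_1>D$, and the proof of~\cite[Lemma~5]{BCEJM} shows that $\bn_{2^j}=2$ for $j\le m$. Letting $D\to\infty$, we find that $\sum_{j>m}w_j\ge1/g$. This is within a constant factor of the value $2^{-m}$ in our theorem.

Theorem~\ref{thm:main} also applies beyond polynomial growth. For example, together with Theorem~\ref{thm:known}(ii) it shows that if $\omega_r\le2^{O(r^\beta)}$ on a class, where $0<\beta<1$, then $\scol_r\le2^{O(r^\beta)}$ on that class.

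Finally, Lemma~\ref{lem:example} provides graphs with $\nabla_r\le d$ and $\scol_r=\Omega(rd^2/\log^2d)$, whenever $d$ and $r/\log d$ are large enough. In this range Theorem~\ref{thm:density} is optimal up to logarithmic factors. Theorem~\ref{thm:classes}(ii) has no logarithmic factor, but it uses a hypothesis at all depths. We do not know whether the logarithm can be removed at a single depth.

\begin{qn}
Is there a constant $C$ such that $\scol_r(G)\le Cr\,(1+\nabla_r(G))^2$ for every graph $G$ and every integer $r\ge1$?
\end{qn}

\end{document}
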